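\documentclass{article}

\usepackage{indentfirst}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\cx}{cx}
\def\Vh{\mathcal V}
\def\ds{\mathbf s}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}

\begin{document}

\title{A universal bound for purely cosmetic surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a knot in any closed oriented $3$--manifold, with irreducible exterior other than a solid torus. We prove that if two surgeries on $K$ give the same oriented manifold, then their slopes have distance at most $66$. For null-homologous knots satisfying a weakened form of Ni's condition on the Thurston norm, the two coefficients must be $\pm r$, where $r$ belongs to a list of $44$ numbers.
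\end{abstract}

\section{Introduction}

The volume and the $\eta$--invariant of a hyperbolic $3$--manifold fit together into one complex number, whose change under Dehn filling can be computed \cite{NZ,Yo,MN}. Hodgson and Kerckhoff \cite{HK1,HK2} found estimates for hyperbolic Dehn filling that do not depend on the manifold being filled. We combine these two theories to constrain cosmetic surgeries.

Manifolds are oriented throughout, and $\cong$ denotes orientation preserving homeomorphism. A {\it knot manifold} is a compact, connected, irreducible $3$--manifold $M$ whose boundary is a torus, other than the solid torus. We write $M(\alpha)$ for the filling along a slope $\alpha$, and $\Delta(\alpha,\beta)=|\alpha\cdot\beta|$ for the distance between two slopes.

\begin{defn}
Two distinct slopes $\alpha,\beta$ are {\it purely cosmetic} if $M(\alpha)\cong M(\beta)$.
\end{defn}

The central problem about such slopes is the Cosmetic Surgery Conjecture.

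\begin{conj}\label{conj}{\rm\cite[Problem~1.81]{Kirby}}
A knot manifold has no purely cosmetic slopes.
\end{conj}

For knots in $S^3$, a proof has been announced in \cite{OAI}, following \cite{NW,Han,DLM}. Much less is known in other manifolds. Let $K\subset Y$ be null-homologous, so that $H_2(Y-K)\cong H_2(Y)$, and let $x$ denote the Thurston norm. Ni \cite{Ni} proved that $Y_r(K)\cong\pm Y_s(K)$ forces $r=\pm s$, provided that $b_1(Y)>0$ and either $x_Y(h)<x_{Y-K}(h)$ for all $h\neq0$, or $x_Y\equiv0\not\equiv x_{Y-K}$. This leaves every pair $\pm r$ undecided. Other results on null-homologous knots are in \cite{La,Du,IJT}. For hyperbolic $M$, Futer, Purcell and Schleimer \cite{FPS,FPS2} made an argument of \cite{BHW} effective, and bounded purely cosmetic slopes in terms of the geometry of $M$, in particular its systole.

Our main theorem has no hypothesis on homology or on the Thurston norm, and its bound is independent of the manifold.

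\begin{thm}\label{thm:Main}
If $\alpha,\beta$ are purely cosmetic slopes for a knot manifold, then $\Delta(\alpha,\beta)\le66$.
\end{thm}

In Ni's setting we obtain the following statement, which contains both \cite[Theorem~1.3]{Ni} and \cite[Theorem~1.4]{Ni}.

\begin{thm}\label{thm:Norm}
Let $K$ be a null-homologous knot in a closed $3$--manifold $Y$. Suppose that
\begin{equation}\label{eq:Dense}
x_Y(h)<x_{Y-K}(h)\quad\text{for a dense set of classes }h\in H_2(Y;\mathbb R).
\end{equation}
Let $r>s$ be rational numbers. If $Y_r(K)\cong\pm Y_s(K)$, then $s=-r$. If $Y_r(K)\cong Y_s(K)$, then moreover $r$ is one of the $44$ numbers
$$\frac1q\quad(1\le q\le33),\qquad\frac2q\quad(q=1,3,\dots,15),\qquad\frac52,\quad\frac53,\quad\frac{10}3.$$
\end{thm}

The first assertion is a small variation on Ni's argument. The second uses Theorem~\ref{thm:Main} and the next result, which is due to Boyer and Lines \cite{BL} when $Y$ is a homology sphere. Here $\ds(q,p)$ is the Dedekind sum.

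\begin{thm}\label{thm:Ded}
Let $K$ be a null-homologous knot in any closed $3$--manifold $Y$. If $p>0$ and $Y_{p/q}(K)\cong Y_{p/q'}(K)$, then $\ds(q,p)=\ds(q',p)$.
\end{thm}

In the hyperbolic case we can bound the slopes themselves. Let $L(\alpha)$ be the normalized length of $\alpha$, namely its length on a cusp torus rescaled to have area $1$.

\begin{thm}\label{thm:Hyp}
Let $M$ be a knot manifold whose JSJ piece containing $\partial M$ is hyperbolic. If $\alpha,\beta$ are purely cosmetic and $L(\alpha)\ge L(\beta)$, then $L(\alpha)<8.8$ and $L(\beta)<7.584$.
\end{thm}

\begin{rem}
As in \cite[Lemma~8.2]{Ag}, distinct slopes at distance less than a prime $n$ have distinct images in $\mathbb P^1(\mathbb F_n)$. So at most $68$ fillings of a knot manifold give the same oriented manifold. In Theorem~\ref{thm:Hyp}, at most $80$ slopes belong to purely cosmetic pairs. No bound on the distance holds if other cusps are left unfilled, by the examples of Ren \cite{Ren}.
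\end{rem}

We do not prove Conjecture~\ref{conj}, even under (\ref{eq:Dense}). The remaining slopes lie outside the range of the Hodgson--Kerckhoff estimates, and we know of no example realizing any of the $44$ values.

\section{Cone deformation theorems}

This section collects the geometric estimates. For a compact $3$--manifold $Q$ whose boundary is a possibly empty union of tori, let $\Vh(Q)$ be the total volume of the hyperbolic pieces of its prime summands. This is a constant multiple of the simplicial volume. It is subadditive under gluing along tori, it is additive if the tori are incompressible, and it strictly drops when cusps of a hyperbolic manifold are filled \cite[Section~6.5]{Th}, \cite{So}. By Perelman's work, a closed Riemannian $3$--manifold $Z$ of scalar curvature at least $-6$ has volume at least $\Vh(Z)$; see \cite[Section~93]{KL} and \cite{AST}.

Let $N$ be a compact manifold with finite volume hyperbolic interior, let $T$ be a boundary torus, and let $(\alpha,\alpha^*)$ be a basis of $H_1(T)$. Consider a hyperbolic cone structure on $N(\alpha)$ with angle $\theta$ along the core. Let $\ell$ be the length of the core, $R$ the radius of its maximal tube, and $z(\theta)$ the complex length of $\alpha^*$ divided by that of $\alpha$. At the complete structure, $z(0)$ is the cusp shape. We orient boundary tori by the convention that makes $\im z>0$ when $\alpha\cdot\alpha^*=1$. Writing $L=L(\alpha)$, we have
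$$\im z(\theta)=\ell/\theta,\qquad \im z(0)=1/L^2.$$
Put $L_0=7.584$, $\gamma=3.3957$ and $\theta_1=2\pi\min\{1,L/L_0\}$.

\begin{thm}[Hodgson--Kerckhoff]\label{thm:HK}
The complete structure on $N$ extends to a smooth family of cone structures on $N(\alpha)$ with angles $0\le\theta\le\theta_1$, complete at all other cusps. For $\theta>0$ they satisfy
$$\cosh2R\ge2,\qquad\theta\ell\ge\gamma\frac{\tanh R}{\cosh2R},\qquad\frac{|z'(\theta)|}{\im z(\theta)}\le\frac1{\theta\sinh^2R}.$$
\end{thm}

The family and the first inequality are given by \cite[Theorem~1.2 and Section~5]{HK2}, applied to the surgery coefficient $2\pi\alpha/\theta_1$. The second inequality is \cite[Theorem~4.4]{HK1}. The third restates the boundary term inequality of \cite[Section~2]{HK1}. Indeed, by \cite[Lemma~2.1]{HK1} the complex length $\mathcal L$ of the core satisfies $\theta\mathcal L'=\mathcal L+\nu\ell$, where $\nu=4\theta^2(x+iy)$ in the notation used there. Thus $|z'|/\im z=|\nu|/\theta$. The boundary term inequality places $\nu\sinh^2R$ in the disk with diameter $[-\frac{2\sinh^2R+1}{2\sinh^2R+3},1]$. For accounts that include unfilled cusps, see \cite[Sections~4 and~5]{FPS} and \cite[Section~4.3]{Mag}.

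We use the parameter $u=\theta^2/L^2$, so that $u\le u_0=4\pi^2/L_0^2=0.68637\ldots$

\begin{lem}\label{lem:Shape}
For $0\le\theta\le\theta_1$, the hyperbolic distance from $z(0)$ to $z(\theta)$ is at most $-\log(1-0.437u)$. In particular, it is less than $0.36$.
\end{lem}
\begin{proof}
We integrate the inequalities as in \cite[Section~5]{HK1}. For $0\le v\le\frac12$ let
$$H(v)=\gamma v\sqrt{\frac{1-v}{1+v}},\qquad U(v)=\frac{\gamma ve^{-v}}{1+v}.$$
Both functions increase, because
\begin{equation}\label{eq:UH}
d\log U=(1-v)\,d\log H=\frac{1-v-v^2}{v(1+v)}\,dv.
\end{equation}
Note that $U(\frac12)=0.68653\ldots>u_0$.

As long as $\theta\ell<H(\frac12)$, define $v$ by $\theta\ell=H(v)$. The first two inequalities of Theorem~\ref{thm:HK} give $1/\cosh2R\le v$. By the third, the hyperbolic speed of $z$ with respect to $\log u$ is at most $v/(1-v)$. Since $H(v)=uL^2\im z$, we get $d\log H(v)/d\log u\le1/(1-v)$. By (\ref{eq:UH}), $U(v)/u$ is non-increasing, and it tends to $1$ as $u\to0$. Hence $v\le w$, where $w=U^{-1}(u)$. In particular $v$ never reaches $\frac12$, and the argument applies to the whole family.

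The distance is therefore at most
$$\delta(u)=\int_0^u\frac w{1-w}\,d\log u=\log\frac{H(w)}{U(w)}.$$
The derivative of $e^{-\delta}$ with respect to $u$ is $-\gamma^{-1}(1+w)^{1/2}(1-w)^{-3/2}$, so $e^{-\delta}$ is concave on $[0,U(\frac12)]$. Its values at the ends are $1$ and $2/\sqrt{3e}=0.70036\ldots$ Comparison with the chord gives $e^{-\delta}\ge1-0.437u$.
\end{proof}

\begin{lem}\label{lem:Smooth}
The cone structure with angle $\theta_1$ has volume at least $\Vh(N(\alpha))$.
\end{lem}
\begin{proof}
We may assume $\theta_1<2\pi$. On the tube the metric is
$$dr^2+k^2\sinh^2r\,d\varphi^2+\cosh^2r\,dl^2,\qquad \varphi\in\mathbb R/2\pi\mathbb Z,\quad k=\theta_1/2\pi.$$
For small $\tau>0$, replace $k$ by the function with $k(R)=\theta_1/2\pi$ and $k'\sinh^2r=-\tau\psi(r)$. Here $\psi$ rises from $0$ to $1$ on $[r_0,2r_0]$, and falls back to $0$ inside $(R/2,R)$ in a way independent of $\tau$. Choose $r_0$ so that $k(0)=1$. The metric is now smooth, and the sectional curvatures of the coordinate planes are
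$$-1,\qquad-1-\frac{k'}k\tanh r,\qquad-1+\frac{\tau\psi'}{k\sinh^2r}.$$
All are at least $-1-O(\tau)$, and the volume tends to the cone volume as $\tau\to0$.

On each cusp the metric is $dr^2+f(r)^2g_{\rm flat}$ with $f'/f=-1$. Far out in the cusp, increase $f'/f$ to $0$ with derivative at most $\tau$, and truncate where $f$ has become constant. The curvature stays above $-1-\tau$, and the change in volume is as small as we like. The double of $N(\alpha)$ has $\Vh=2\Vh(N(\alpha))$. Apply Perelman's inequality to it and let $\tau\to0$.
\end{proof}

\begin{prop}\label{prop:Vol}
If $\alpha,\beta$ are slopes on $T$ with $L(\alpha)\ge8.8$ and $L(\beta)<L_0$, then $\Vh(N(\beta))<\Vh(N(\alpha))$.
\end{prop}
\begin{proof}
By the Schl\"afli formula, the volume lost along a cone deformation is $\frac12\int\ell\,d\theta=\frac14\int L^2\im z\,du$. By Lemma~\ref{lem:Shape}, the last integrand lies between $1-0.437u$ and its reciprocal. The deformation for $\alpha$ reaches angle $2\pi$ with $u\le4\pi^2/8.8^2<0.5098$. The one for $\beta$ ends at $u=u_0$. Using Lemma~\ref{lem:Smooth} for $\beta$, we find
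\begin{align*}
4\big(\Vh(N)-\Vh(N(\alpha))\big)&\le\int_0^{0.5098}\frac{du}{1-0.437u}<0.577,\\
4\big(\Vh(N)-\Vh(N(\beta))\big)&\ge\int_0^{u_0}(1-0.437u)\,du>0.583.\qedhere
\end{align*}
\end{proof}

\section{A surgery formula}

\begin{defn}
A {\it splitting} of a compact $3$--manifold is a decomposition along disjoint tori into pieces, each of which is either finite volume hyperbolic, or equipped with a Seifert fibration whose base orbifold $B$ has $\chi(B)\le0$.

Let $\alpha$ be a slope on a boundary torus lying in the piece $N$. If $N$ is hyperbolic, $\alpha$ is {\it good} when $L(\alpha)\ge L_0$. If $N$ is Seifert fibered with fiber $\phi$, then $\alpha$ is {\it good} when $\alpha\ne\phi$ and $\chi(B)+1/\Delta(\alpha,\phi)\le0$. All other slopes are {\it bad}.
\end{defn}

A manifold with a splitting is aspherical, and its filling along a good slope inherits a splitting. Let $M$ be a knot manifold. By geometrization, its JSJ decomposition gives a splitting. Let $N$ be the piece containing $T=\partial M$.

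Fix a basis $(\lambda,\lambda^*)$ of $H_1(T)$ such that $\lambda\cdot\lambda^*=1$ and $\lambda$ vanishes in $H_1(M;\mathbb Q)$. We identify $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\mathbb Z)$ with the basis
$$\alpha=a\lambda+c\lambda^*,\qquad\alpha^*=b\lambda+d\lambda^*,$$
and write $c_g=c$. When $\alpha$ is good, put
$$\zeta(g)=\int_0^1z(2\pi\sqrt t)\,dt\qquad\text{or}\qquad\zeta(g)=\frac{\phi\cdot\alpha^*}{\phi\cdot\alpha},$$
according as $N$ is hyperbolic or Seifert fibered.

Let $\mathsf S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $\mathsf T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Rademacher's function $\Phi\colon PSL_2(\mathbb Z)\to\mathbb Z$ satisfies $\Phi(\mathsf S)=0$, $\Phi(\mathsf T^n)=n$ and
\begin{equation}\label{eq:Rad}
\Phi(gh)=\Phi(g)+\Phi(h)-3\sgn(c_gc_hc_{gh});
\end{equation}
see \cite[Chapter~4]{RG}. In particular $\Phi(g^{-1})=-\Phi(g)$. This section proves the following formula.

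\begin{thm}\label{thm:Surg}
There is an invariant $\Theta(Z)\in\mathbb C$ of closed oriented $3$--manifolds admitting a splitting, with the following property. For each knot manifold $M$ there is a constant $C$ such that
$$\Theta(M(\alpha))=C+\zeta(g)-\Phi(g)$$
for all bases $g=(\alpha,\alpha^*)$ with $\alpha$ good.
\end{thm}

For long fillings of a hyperbolic $M$, this is essentially the formula of Yoshida \cite{Yo} and Meyerhoff--Neumann \cite{MN}. We need it for toroidal manifolds as well, and with values in $\mathbb C$ rather than $\mathbb C/\mathbb Z$, so we give a proof. The local computation is modeled on \cite{KK}. The relation between $\Phi$ and signatures is classical \cite{At}.

\subsection{Connections with torus symmetry}

All connections are on complexified tangent bundles. A connection with curvature $F$ has Pontryagin form $P=-\frac1{8\pi^2}\tr(F\wedge F)$. Given a connection $\nabla$ over a closed $3$--manifold $Z$, choose a compact $4$--manifold $X$ bounded by $Z$. Extend $\nabla\oplus d$ from a collar over $X$, and set
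$$E(Z,\nabla)=\int_XP-3\sigma(X).$$
This is independent of the choices, by the signature theorem and Novikov additivity. Along a path of connections, $E$ changes by the integral of $P$ over $[0,1]\times Z$. This form vanishes over any region where all the connections are flat, since there $F=dt\wedge\dot\nabla$.

For a vector field $\xi$, let $A_\xi$ be the endomorphism $\nabla_\xi-\mathrm{Lie}_\xi$. Let $x,y\in\mathbb R/\mathbb Z$ be coordinates on $T^2$. On $T^2\times[0,1]$ we write $d$ for the connection that makes the coordinate fields parallel. A $T^2$--invariant connection is then $d+A_x\,dx+A_y\,dy+A_r\,dr$. We say that it has {\it shape} $z\in\mathbb C$ if $A_y=zA_x$, and we put $\kappa=-\frac1{8\pi^2}\tr A_x^2$.

\begin{lem}\label{lem:Local}
For a path of invariant connections of shapes $z(t)$, we have $P=d\kappa\wedge dx\wedge dz\wedge dy$. Hence
$$\int P=\epsilon\int\big(\kappa|_{r=0}-\kappa|_{r=1}\big)\,dz,$$
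where the sign $\epsilon$ depends only on orientation conventions.
\end{lem}
\begin{proof}
Let $D=d+A_r\,dr$, a connection over the $(t,r)$--square. Then
$$F=DA_x\wedge(dx+z\,dy)+A_x\,dz\wedge dy+F_D.$$
Only the product of the first two terms contributes to $\tr(F\wedge F)$, and $2\tr(A_xDA_x)=d\tr A_x^2$.
\end{proof}

The lemma also applies to a solid torus $S_\alpha$, where $x,y$ run along $\alpha,\alpha^*$ and the core is $r=0$. On the core $\partial_x$ vanishes and $A_x$ has eigenvalues $0,\pm2\pi i$, so $\kappa=1$ there. Interpolating between the Euclidean connection near the core and $d$ near the boundary gives a connection $\nabla^0$ of shape $0$. Then
$$\nabla^z=\nabla^0+zA_x\,dy$$
has shape $z$ and equals $d$ near the boundary. By the lemma, linear interpolation between two connections of the same shape does not change $E$.

On a hyperbolic $3$--manifold, the complexified tangent bundle is the bundle of germs of Killing fields, with fiber $\mathfrak{sl}_2(\mathbb C)$ \cite[Section~2]{HK1}. It thus has a canonical flat connection, and $A_\xi=-\mathrm{ad}\,\xi$ for a Killing field $\xi$. On a tube of cone angle $\theta$, this connection has shape $z(\theta)$ and $\kappa=\theta^2/4\pi^2$. On a cusp, its shape is the cusp shape and $\kappa=0$.

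\subsection{The invariant}

\begin{construction}\label{constr}
Consider a manifold with a splitting. Give the boundary tori of the pieces collars $T^2\times[0,1]$, with boundary at $r=0$, such that the gluing maps are affine and the following choices are possible.

Identify each hyperbolic piece with a horospherical truncation of the complete manifold, so that the metric is $T^2$--invariant on the collars. Take the flat connection. On each collar, where it has the form $d+A$, replace it by $d+\psi(r)A$, with $\psi=0$ near $0$ and $\psi=1$ near $1$.

On each Seifert piece choose a circle action along the fibers. Its generator $\xi$ is defined up to sign, and we require it to have constant coefficients on the collars. Take an invariant connection with $A_\xi=0$ which equals $d$ near the boundary. Such connections exist near each fiber and form a convex set, so one exists globally by a partition of unity on the base.

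We call the resulting connection {\it admissible}.\qed
\end{construction}

Let $\mathbb K$ be the oriented $I$--bundle over the Klein bottle. We recall the classification of Seifert fibrations \cite[Theorem~5.1]{JN}. A closed oriented manifold has at most one, up to orientation preserving isomorphism, with three families of exceptions. These are lens spaces, including $S^3$ and $S^1\times S^2$; prism manifolds, which have one fibration over $S^2$ and one over $\mathbb{RP}^2$; and the double of $\mathbb K$, which has the doubles of the two fibrations of $\mathbb K$.

\begin{lem}\label{lem:Inv}
For closed $Z$, the number $E(Z,\nabla)$ is the same for all splittings and all admissible connections.
\end{lem}
\begin{proof}
First fix the splitting. The hyperbolic metrics are unique by Mostow--Prasad rigidity. The other choices are the truncations, collars, cutoff functions, circle actions, connections on Seifert pieces, and translation parts of the gluing maps. Up to diffeomorphism, any two sets of choices are joined by a path, and we may trivialize the path so that the collars and circle actions do not move. Then $P=0$ on $[0,1]\times Z$. On hyperbolic pieces this follows from flatness and Lemma~\ref{lem:Local}. On Seifert pieces it holds because $\iota_\xi F=0$.

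Next, the following changes of splitting preserve $E$.
\begin{enumerate}
\item Deleting a torus along which the fibrations match. An admissible connection remains admissible.
\item Changing the fibration of a piece $T^2\times I$ or $\mathbb K$. The connection of a Euclidean metric is admissible for all its fibrations.
\item Absorbing a piece $T^2\times I$, with the connection $d$, into the collar of another piece.
\end{enumerate}
These moves turn any splitting into the JSJ decomposition, which is unique up to isotopy \cite[Section~1.6]{AFW}. The fibration of a piece with boundary is unique up to isotopy, except in the cases covered by the second move. If $Z$ is itself Seifert fibered, we use the classification. The only aspherical exception is the double of $\mathbb K$, whose fibrations are related by the first two moves.
\end{proof}

We define $\Theta(Z)=\epsilon E(Z,\nabla)$, where $\nabla$ is admissible.

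\subsection{Changing the slope}

Let $\alpha,\beta$ be distinct slopes, and form the lens space $\Lambda=S_\alpha\cup(T\times I)\cup S_\beta$. Glue $M\times I$ to $\Lambda\times[0,1]$ along $T\times I\subset\Lambda\times\{1\}$. This gives a $4$--manifold $X_{\alpha\beta}$ with boundary $M(\beta)\sqcup-M(\alpha)\sqcup\Lambda$. In the next lemma $M$ may be any compact connected $3$--manifold bounded by a torus.

\begin{lem}\label{lem:Cob}
With any local coefficients, $H_*(X_{\alpha\beta},M(\alpha))\cong H_*(S_\beta,T)$. The rational intersection form of $X_{\alpha\beta}$ is the sum of a zero form and
$$\left\langle\pm\frac{(\lambda\cdot\alpha)(\lambda\cdot\beta)}{\alpha\cdot\beta}\right\rangle,$$
where the sign is universal.
\end{lem}
\begin{proof}
The first claim holds because $X_{\alpha\beta}\simeq M\cup S_\alpha\cup S_\beta$. By the Mayer--Vietoris sequence, $H_2(X_{\alpha\beta};\mathbb Q)$ is spanned by $H_2(M)$, which lies in the radical, and one more class. That class is the union of rational chains bounded by $\lambda$ in $M$ and in $\Lambda$. Pushing it in the $I$ direction shows that its square is, up to sign, the linking number in $\Lambda$ of two parallel copies of $\lambda$. If $\lambda=m\alpha+n\beta$ with $m,n\in\mathbb Q$, this is $\pm mn(\alpha\cdot\beta)$.
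\end{proof}

Fix an admissible connection $\nabla_M$ on $M$. For every basis $g=(\alpha,\alpha^*)$ let
$$G(g)=\epsilon E(M(\alpha),\nabla_M\cup\nabla^0).$$
By Lemma~\ref{lem:Local}, we have $G(-g)=G(g)$ and
\begin{equation}\label{eq:Shift}
\epsilon E(M(\alpha),\nabla_M\cup\nabla^z)=G(g)+z.
\end{equation}

\begin{lem}\label{lem:G}
The function $G+\Phi$ is constant.
\end{lem}
\begin{proof}
Shape $0$ in the basis $g\mathsf T=(\alpha,\alpha+\alpha^*)$ is shape $-1$ in the basis $g$. Hence $G(g\mathsf T)=G(g)-1$.

For $g\mathsf S=(\alpha^*,-\alpha)$ we use $X_{\alpha\alpha^*}$. On $M\times I$ take the pullback of $\nabla_M$, for which $P=0$. In the coordinates given by $g$, the rest of $X_{\alpha\alpha^*}$ and the prescribed connection on its boundary do not depend on $g$. So we can fix one extension over it, and one connection on $\Lambda$, for all $g$. Lemma~\ref{lem:Cob} gives
$$G(g\mathsf S)=G(g)+k+3\epsilon'\sgn(cd),$$
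where the number $k$ and the sign $\epsilon'$ are independent of $g$. Applying this twice gives $k=0$. Applying both rules along $(\mathsf{ST})^3=-1$, starting from the identity, gives $3\epsilon'-3=0$. By (\ref{eq:Rad}), $G+\Phi$ is now invariant under right multiplication by $\mathsf S$ and $\mathsf T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Surg}]
By Lemma~\ref{lem:G}, it suffices to show that $\Theta(M(\alpha))=G(g)+\zeta(g)$.

Suppose $N$ is Seifert fibered. Since $\phi=(\phi\cdot\alpha^*)\alpha-(\phi\cdot\alpha)\alpha^*$, the connection $\nabla^{\zeta(g)}$ has $A_\xi=0$ for the linear field $\xi$ along $\phi$. Thus $\nabla_M\cup\nabla^{\zeta(g)}$ is admissible, and (\ref{eq:Shift}) applies.

Suppose $N$ is hyperbolic. Removing a tube and the cusps from the structures in Theorem~\ref{thm:HK} gives hyperbolic metrics on the compact manifold $N$, for $0\le\theta\le2\pi$. Each peripheral holonomy lies in a complex one-parameter subgroup that varies smoothly, also at $\theta=0$. Using its orbits as level tori, we arrange that the metrics are smooth in $\theta$ and invariant on the fixed collars. Cut off their flat connections as in Construction~\ref{constr}, and keep $\nabla_M\cup\nabla^0$ outside $N$.

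Put $t=\theta^2/4\pi^2$. Along this path $P$ is supported on the collar of $T$, where $\kappa$ runs from $0$ to $t$. So $\epsilon E$ changes by $-\int t\,dz$. Next deform $\nabla^0$ to $\nabla^{z(2\pi)}$, which adds $z(2\pi)$. The connection now has shape $z(2\pi)$ on the union of $S_\alpha$ and the collar of $T$. We may replace it there by the flat connection of the hyperbolic manifold $N(\alpha)$ without changing $E$. The result is admissible, so
$$\Theta(M(\alpha))=G(g)+z(2\pi)-\int t\,dz=G(g)+\int_0^1z\,dt.\qedhere$$
\end{proof}

\section{Cosmetic surgeries}

\subsection{Good slopes}

\begin{lem}\label{lem:Trace}
Let $\alpha,\beta$ be purely cosmetic, and let $g=(\alpha,\alpha^*)$ and $g'=(\beta,\beta^*)$ be bases with $\Phi(g)=\Phi(g')$. Then $|\tr(g'g^{-1})|\ge3$.
\end{lem}
\begin{proof}
Neither slope is $\lambda$, since $M(\lambda)$ has larger $b_1$ than every other filling. For $\alpha\ne\lambda$, the order of the torsion of $H_1(M(\alpha))$ is proportional to $\Delta(\alpha,\lambda)$. After changing the signs of $g,g'$ we may therefore write
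$$\alpha=q\lambda+p\lambda^*,\qquad\beta=q'\lambda+p\lambda^*,\qquad p>0.$$
Let $m=g'g^{-1}$. By (\ref{eq:Rad}), $\Phi(m)=3\sgn c_m$. If $c_m=0$, then $m=\pm\mathsf T^n$ with $n=\Phi(m)=0$, and the slopes coincide. So $\Phi(m)=\pm3$.

If $\tr m=0$, then $m^2=-1$ and (\ref{eq:Rad}) gives $\Phi(m)=0$. If $\tr m=\pm1$, then $m^2=\pm m^{-1}$ and (\ref{eq:Rad}) gives $\Phi(m)=\pm1$. Both are impossible.

It remains to exclude $m=\pm h\mathsf T^nh^{-1}$, where $nc_h\ne0$. The lower left entry of $h\mathsf T^nh^{-1}$ is $-nc_h^2$, so (\ref{eq:Rad}) gives $\Phi(m)=n-3\sgn n$. The equation $\Phi(m)=3\sgn c_m$ forces
$$m=-h\mathsf T^{\pm6}h^{-1}.$$
Then $\beta\equiv-\alpha\pmod3$, so $3\mid p$ and $q'\equiv-q\not\equiv0\pmod3$. Moreover $p|q-q'|=\Delta(\alpha,\beta)$ is $6$ times a square. Thus $p=3^jp_0$ with $j$ odd and $3\nmid p_0$.

For a compact $4$--manifold, the Witt class of the linking form of the boundary is determined by the rational intersection form \cite{AHV}. By Lemma~\ref{lem:Cob}, the difference between the Witt classes for $M(\alpha)$ and $M(\beta)$ is unchanged if we replace $M$ by the solid torus with meridian $\lambda$. Hence the linking forms $\langle q/p\rangle$ and $\langle q'/p\rangle$ are Witt equivalent. As $j$ is odd, their $3$--primary parts are Witt equivalent to $\langle qp_0/3\rangle$ and $\langle-qp_0/3\rangle$. These are the two different generators of $W(\mathbb F_3)\cong\mathbb Z/4$, a contradiction.
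\end{proof}

\begin{prop}\label{prop:Good}
Two good slopes on a knot manifold are never purely cosmetic.
\end{prop}
\begin{proof}
Suppose they are. Since $\Phi(g'\mathsf T)=\Phi(g')+1$, we can choose bases with $\Phi(g)=\Phi(g')$. Theorem~\ref{thm:Surg} gives $\zeta(g)=\zeta(g')$. The change of basis acts on shapes by an element $f\in PSL_2(\mathbb Z)$ of trace $\pm\tr(g'g^{-1})$. By Lemma~\ref{lem:Trace}, $f$ is hyperbolic, with translation length at least $2\,\mathrm{arccosh}\frac32>1.9$.

If $N$ is Seifert fibered, then $f$ fixes the rational number $\zeta(g)$, which is impossible.

If $N$ is hyperbolic, then $f$ takes the cusp shape in the basis $g$ to the cusp shape in the basis $g'$. Hyperbolic disks in the upper half-plane are Euclidean disks, hence are closed under averaging. By Lemma~\ref{lem:Shape}, both cusp shapes are within $0.36$ of $\zeta(g)=\zeta(g')$. So $f$ moves a point by at most $0.72$, again a contradiction.
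\end{proof}

From now on, $W$ denotes the union of the pieces other than $N$.

\begin{proof}[Proof of Theorem~\ref{thm:Hyp}]
Proposition~\ref{prop:Good} gives $L(\beta)<L_0$. If $L(\alpha)\ge8.8$, then Proposition~\ref{prop:Vol} gives the contradiction
$$\Vh(M(\beta))\le\Vh(N(\beta))+\Vh(W)<\Vh(N(\alpha))+\Vh(W)=\Vh(M(\alpha)).\qedhere$$
\end{proof}

\subsection{Bad slopes on a Seifert piece}

Let $\Xi(Q)$ be the sum of $\max\{0,-\chi(B)\}$ over the Seifert pieces of the JSJ decompositions of the prime summands of $Q$. Put $\cx(Q)=(\Vh(Q),\Xi(Q))$, ordered lexicographically. The moves in Lemma~\ref{lem:Inv} show that $\cx$ can be read off from any splitting.

If $\alpha$ is a bad slope on a Seifert piece $N$, then $N(\alpha)$ is a connected sum of solid tori, spherical manifolds and manifolds covered by $S^2\times\mathbb R$. For $\alpha=\phi$ this is proved in \cite{He}. Otherwise it holds because the new base orbifold has positive Euler characteristic.

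\begin{lem}\label{lem:Cx}
Suppose $Q$ has a splitting, and $Q'$ is obtained by filling some boundary tori, one of which lies in the piece $N$. Then $\cx(Q')\le\cx(Q)$, with strict inequality unless $N$ is Seifert fibered and $\chi(B)=0$. If $N$ is Seifert fibered and the slope is bad, then $\cx(Q')\le\cx(W)$.
\end{lem}
\begin{proof}
We induct on the number of pieces, and then on the number of filled tori. If $N$ is hyperbolic, then $\Vh$ strictly drops. Let $N$ be Seifert fibered. Filling along a good slope preserves the splitting and lowers $\Xi$, and induction handles the remaining tori. If the slope is bad, then $Q'$ is built by connected sums from the components of a filling of $W$ and from manifolds with $\cx=0$. By induction,
$$\cx(Q')\le\cx(W)=\cx(Q)+(0,\chi(B)).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Write $\Delta=\Delta(\alpha,\beta)$. We induct on the number of JSJ pieces. If $N$ is hyperbolic, Theorem~\ref{thm:Hyp} gives
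$$\Delta\le L(\alpha)L(\beta)<8.8\times7.584<67.$$
So let $N$ be Seifert fibered, and put $a=\Delta(\alpha,\phi)$ and $b=\Delta(\beta,\phi)$. By Proposition~\ref{prop:Good}, we may assume that $\alpha$ is bad.

\medskip\noindent{\it Case 1: $N$ has more than one boundary torus.} Here $\chi(B)\le-\frac12$. A bad slope other than $\phi$ exists only if $N$ is a cable space, and it then has distance $1$ from $\phi$. In that situation $W$ is a knot manifold and the filling of $N$ is a solid torus.

Suppose $\beta$ is good. By Lemma~\ref{lem:Cx},
$$\cx(W)\ge\cx(M(\alpha))=\cx(M(\beta))=\cx(W)+(0,-\chi(B)-1/b).$$
So equality holds and $b\le2$. If $\alpha=\phi$, then $\Delta=b\le2$. Otherwise $M(\alpha)$ is a filling of $W$ with the same complexity, and Lemma~\ref{lem:Cx} forces $W=\mathbb K$. This is impossible, as $M(\beta)$ is aspherical and no filling of $\mathbb K$ is.

Suppose $\beta$ is bad. If one slope is $\phi$, then $\Delta=1$. Otherwise $N(\alpha)$ and $N(\beta)$ are solid tori whose meridians have distance $w^2\Delta$, where $w$ is the order of the singular fiber \cite{Go}. These meridians are purely cosmetic for $W$, and we conclude by induction.

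\medskip\noindent{\it Case 2: $N=M$.} Sharper results are known here \cite{Ro,Mat}, but the bound has a short proof. As $M(\alpha)$ is not aspherical, $\beta$ is also bad. If $M=\mathbb K$, we use its fibration over the disk. Otherwise $\chi(B)\le-\frac16$.

Suppose one slope, say $\alpha$, is $\phi$. Then $M\neq\mathbb K$, because $\phi$ gives the only non-prime filling of $\mathbb K$. So $\Delta=b<6$.

Now suppose $a,b\ge1$. The two fillings are fibered over the same surface, $S^2$ or $\mathbb{RP}^2$, and their Euler numbers differ by $\Delta/ab\ne0$. By the classification they are lens spaces. Over $\mathbb{RP}^2$, the orbifold $B$ has a single cone point, of order $w\ge2$, and $a=b=1$. A filling with Euler number $e\neq0$ has $|\pi_1|=4w^2|e|$ and $|H_1|=4w$. So both Euler numbers are $\pm1/w$, and $\Delta\le1$.

Over $S^2$, the orbifold $B$ has two cone points, of orders $p_1,p_2$, and $a=b=1$. Since $|H_1|=p_1p_2|e|$, we may assume that $M(\alpha)$ and $-M(\beta)$ both have Euler number $-\Delta/2$. Then $M(\alpha)$ bounds a linear plumbing with central weight $-k$ and arms given by the continued fractions of $p_i/q_i$, where $0<q_i<p_i$. Likewise $-M(\beta)$ bounds one with central weight $-k'$ and arms $p_i/(p_i-q_i)$. Here
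$$k=\frac\Delta2+\frac{q_1}{p_1}+\frac{q_2}{p_2},\qquad k'=\frac\Delta2+2-\frac{q_1}{p_1}-\frac{q_2}{p_2}.$$
If $\Delta\ge2$, then all weights are at most $-2$. For such a chain with weights $-n_i$, the sum $I=\sum(n_i-3)$ is an invariant of the oriented lens space, and $I(Z)+I(-Z)=-2$ by Riemenschneider's duality \cite{Ri}. Applying this to the whole chains and to the two pairs of arms gives $-2=(k-3)+(k'-3)-4$. Hence $\Delta=6$.
\end{proof}

\subsection{Null-homologous knots}

\begin{proof}[Proof of Theorem~\ref{thm:Ded}]
Assume $q\ne q'$, and let $n=12p\,(\ds(q,p)-\ds(q',p))$. We show that $|n|\le6$ and $12\mid n$.

For a closed $3$--manifold $Z$ and a unitary character $\omega$ of $H_1(Z)$, let $\rho(Z,\omega)$ be the invariant of Atiyah, Patodi and Singer \cite{APS}. It equals $\sigma(X)-\sigma_\omega(X)$ whenever $(Z,\omega)$ bounds $(X,\omega)$. Let $\bar\rho(Z)$ be its average over all $\omega$ with $\omega^p=1$. For lens spaces, $\bar\rho(L(p,q))=\pm4\ds(q,p)$ with a universal sign \cite{BL}.

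Let $M$ be the exterior of $K$, let $\mu$ be the meridian, and let $X=X_{\alpha\beta}$ be the cobordism for the two slopes. The characters with $\omega^p=1$ are the same for $M$, for $X$ and for both fillings. The values $\omega(\mu)$ are equidistributed over the $p$th roots of unity, and
\begin{equation}\label{eq:Rho}
\rho(M(\beta),\omega)-\rho(M(\alpha),\omega)=\sigma(X)-\sigma_\omega(X)-\rho(\Lambda,\omega).
\end{equation}
If $\omega(\mu)\ne1$, then $H_*(S_\beta,T;\omega)=0$. By Lemma~\ref{lem:Cob}, $\sigma_\omega(X)=0$ and (\ref{eq:Rho}) has the same value as for the unknot in $S^3$. If $\omega(\mu)=1$, then $\rho(\Lambda,\omega)=0$, and both signatures have absolute value at most $1$ by the same lemma. In this case (\ref{eq:Rho}) is at most $2$ in absolute value, and it vanishes for the unknot. The average of (\ref{eq:Rho}) for $K$ is zero. Therefore $4|\ds(q,p)-\ds(q',p)|\le2/p$, that is, $|n|\le6$.

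The definition of the Dedekind sum gives
$$12p\,\ds(q,p)=2q(p-1)(2p-1)-3p(p-1)-12\sum_{i=1}^{p-1}i\lfloor qi/p\rfloor.$$
So $n\equiv2(q-q')(p-1)(2p-1)\pmod{12}$. As $(q-q')(p-1)$ is even, $4\mid n$. If $3\nmid p$, then $3\mid(p-1)(2p-1)$ and we are done.

Suppose $3\mid p$. The linking form of $Y_{p/q}(K)$ is the orthogonal sum of that of $Y$ and $\langle-q/p\rangle$. A $3$--primary linking form is a sum of forms $\langle u/3^j\rangle$, and for each $j$ the product of the numerators modulo $3$ is an invariant \cite{Wa}. Hence $q\equiv q'\pmod3$, and again $12\mid n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Norm}]
Neither coefficient is $0$, by comparing $b_1$. So we may identify $H_2$ of each surgery with $H_2(Y)$. We use the same three facts as \cite{Ni}.
\begin{enumerate}
\item If $\widehat{HF}(Z,\mathfrak s)\ne0$, then $\langle c_1(\mathfrak s),h\rangle\le x_Z(h)$ for all $h$ \cite{OSz}. For each integral $h$, equality holds for some $\mathfrak s$ whose group has positive rank \cite[Theorem~2.3]{Ni}.
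\item If $\widehat{HF}(Y,\mathfrak s)=0$, then the total rank of $\widehat{HF}(Y_{p/q}(K))$ in the Spin$^c$ structures lying over $\mathfrak s$ is $|q|$ times a constant independent of $p/q$ \cite[Theorem~3.1]{Ni}.
\item If $h$ is integral and $x_Y(h)<x_{Y-K}(h)$, then $x_{Y_{p/q}(K)}(h)=x_{Y-K}(h)$ for all $p/q\in\mathbb Q$ \cite[Corollary~2.4]{Ga}.
\end{enumerate}
Let $v(Z)$ be the total rank of $\widehat{HF}(Z)$ in the Spin$^c$ structures whose real Chern class is a vertex of the dual Thurston polytope. Then $v(-Z)=v(Z)$, and $v(Z)>0$ by the first fact applied to a generic $h$.

By (\ref{eq:Dense}), the third fact and continuity, every nonzero rational surgery has Thurston norm $x_{Y-K}$. A vertex of its dual polytope agrees with $x_{Y-K}$ on a nonempty open set of classes. By (\ref{eq:Dense}) it exceeds $x_Y$ somewhere, so $\widehat{HF}(Y,\mathfrak s)=0$ whenever $c_1(\mathfrak s)$ is that vertex. The second fact gives $v(Y_{p/q}(K))=|q|C$ for a constant $C>0$. Thus the unoriented surgered manifold determines $|q|$, and its homology determines $|p|$. This proves $s=-r$.

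Now suppose $Y_{p/q}(K)\cong Y_{-p/q}(K)$ with $p,q>0$. Write the exterior of $K$ as $M\#Y'$, with $M$ irreducible and $Y'$ closed. By (\ref{eq:Dense}), $M$ is not a solid torus. By uniqueness of prime decompositions, the two slopes are purely cosmetic for $M$. Theorem~\ref{thm:Main} gives $2pq\le66$.

Theorem~\ref{thm:Ded} gives $\ds(q,p)=\ds(-q,p)=-\ds(q,p)$, so $\ds(q,p)=0$. The reciprocity law \cite{RG} then reads
$$p\cdot12q\,\ds(p,q)=p^2+q^2+1-3pq,$$
and hence $p\mid q^2+1$. The fractions with $pq\le33$ and $p\mid q^2+1$ are exactly those listed.
\end{proof}

\end{document}
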